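# Gaussian heat kernel asymptotics along the trajectory of a random walk on an ergodic network

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study reversible random walks on stationary ergodic networks in $\mathbb Z^d$. Edges may be missing or arbitrarily long, and the only integrability assumption is a finite mean square jump. In this generality, Gaussian heat kernel bounds and the local limit theorem are false. We prove that both hold, with the exact Gaussian exponent, at the position of the walk: if the diffusion matrix is invertible, then almost surely $\log\bigl(p_n(0,X_n)/g_n(X_n)\bigr)=o(1+|X_n|^2/n)$, where $g_n$ is the limiting Gaussian kernel. Invertibility is also necessary. For walks on ergodic discrete point processes, we obtain the uniform local limit theorem and pointwise sublinearity of the corrector when the gaps have a moment of order $p>d$. The exponent $d$ cannot be lowered.

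## 1. Introduction

Heat kernel estimates are a central tool in the study of reversible random walks in random media. On supercritical percolation clusters, Gaussian bounds are due to Barlow [Bar] and the local limit theorem (LLT for short) to Barlow and Hambly [BH]. Independent conductances bounded from below are treated in [BD].

For ergodic nearest-neighbor conductances, the known results assume a $p$-th moment of the conductances and a $q$-th moment of their inverses. Andres, Deuschel and Slowik [ADS1, ADS2] proved the LLT and Gaussian upper bounds when $1/p+1/q<2/d$. For the variable speed walk, Bella and Schäffner [BS] proved the LLT when $1/p+1/q<2/(d-1)$ and $q>d/2$. Missing edges are allowed in [ACS] under volume and isoperimetric hypotheses, and long edges in [CKW, ACSY] under further moment conditions. The Gaussian lower bounds of [AH] use assumptions on correlations. Some restriction is unavoidable: for $d\ge5$, the return probability can decay much more slowly than $n^{-d/2}$ even when the conductances are bounded and independent [BBHK].

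Our starting point is the paper of Kubota [Kub], who proved the quenched invariance principle for the walk of Berger and Rosenthal [BR] on finitely dependent discrete point processes. He left heat kernel estimates for that model open, and pointed out how little is known about them for general ergodic configurations. We show that a sharp form of these estimates holds with no ellipticity, higher moment, isoperimetric or mixing hypothesis.

Let $d\ge2$. An environment $\omega$ is a family of conductances $\omega(x,y)=\omega(y,x)\in[0,\infty)$, $x,y\in\mathbb Z^d$. The shifts are $T_z\omega(x,y)=\omega(x+z,y+z)$. Put $\mu(x)=\sum_y\omega(x,y)$ and $\mathcal P=\{x:\mu(x)>0\}$. We assume that the law $\mathbb Q$ of $\omega$ satisfies the following.

- **(A1)** $\mathbb Q$ is stationary and ergodic.
- **(A2)** $0<E_{\mathbb Q}\sum_x\omega(0,x)(1+|x|^2)<\infty$.
- **(A3)** Almost surely, the edges of positive conductance make $\mathcal P$ connected, and $\omega(x,x)\ge\mu(x)/3$ for all $x$.

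The last inequality serves to remove periodicity. It holds for the lazy version of any walk, and for the constant speed continuous-time walk observed at integer times.

Let $m=E_{\mathbb Q}\mu(0)$ and $\mathbb P(d\omega)=m^{-1}\mu(0)\mathbb Q(d\omega)$. Under the quenched law $P^x_\omega$, the walk $(X_n)$ starts at $x\in\mathcal P$ and has transition kernel $P(x,y)=\omega(x,y)/\mu(x)$. We write $\mathbf P=\mathbb P\otimes P^0_\omega$ for the annealed law and $\mathbf E$ for its expectation. The heat kernel is $p_n(x,y)=P^x_\omega(X_n=y)/\mu(y)$. The diffusion matrix $D$ is the symmetric matrix given by
$$v\cdot Dv=\inf_{G\text{ bounded}}\mathbf E\bigl[(v\cdot X_1+G(T_{X_1}\omega)-G(\omega))^2\bigr].$$
It is invertible, for instance, when the nearest-neighbor resistances are integrable [Bis], and on the infinite cluster of supercritical independent nearest-neighbor conductances [ABDH]. When $D$ is invertible, set
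$$\|x\|^2=x\cdot D^{-1}x,\qquad g_n(x)=\frac{e^{-\|x\|^2/2n}}{m(2\pi n)^{d/2}\sqrt{\det D}}.$$

**Theorem 1.1.** *If $D$ is invertible, then for $\mathbb P$-a.e. $\omega$, $P^0_\omega$-almost surely,*
$$\log\frac{p_n(0,X_n)}{g_n(X_n)}=o\Bigl(1+\frac{|X_n|^2}{n}\Bigr)\qquad(n\to\infty).\tag{1.1}$$
*If $D$ is singular, then $n^{d/2}p_n(0,X_n)\to\infty$ in $\mathbf P$-probability.*

Thus the walk eventually stops visiting the space-time points at which the heat kernel is anomalous. Two bounds that are uniform in space lie behind (1.1). A *stationary set* is a set of the form $S=\{x\in\mathcal P:T_x\omega\in\Omega_S\}$ with $\Omega_S$ measurable, and its *density* is $\mathbb P(\Omega_S)$.

**Theorem 1.2.** *Let $D$ be invertible and $0<\varepsilon<1/4$. There is a stationary set $S$ of density at least $1-\varepsilon$ such that, for $\mathbb P$-a.e. $\omega$, the following hold with some $C=C(\omega,\varepsilon)<\infty$.*

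*(i) There is an event $A$ with $P^0_\omega(A)\ge1-\varepsilon$ such that, for all $n\ge1$ and $x\in\mathcal P$,*
$$P^0_\omega(A,\ X_n=x)\le C\mu(x)\,n^{-d/2}e^{-(1-\varepsilon)\|x\|^2/2n}.$$

*(ii) For all $n\ge C$ and all $y\in S$ with $|y|\le n/C$,*
$$p_n(0,y)\ge C^{-1}n^{-d/2}e^{-(1+\varepsilon)\|y\|^2/2n}.$$

We now return to discrete point processes. Let $\mathcal P$ be a nonempty stationary ergodic subset of $\mathbb Z^d$. By Poincaré recurrence, an axis-parallel line that meets $\mathcal P$ does so infinitely often in both directions. Join consecutive points of each such line by an edge of conductance $1$, and put $\omega(x,x)=2d$ on $\mathcal P$. This is the lazy version of the walk in [BR, Kub]. Let $\gamma_e$ be the length of the edge leaving $0$ in the direction $e$.

We assume that this graph is connected. That is automatic under the finite dependence assumption of [Kub], since any two distant parallel lines in a coordinate plane are then joined by a transversal line.

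**Theorem 1.3.** *Suppose that the graph is connected and that $\mathbf E\gamma_e^2<\infty$ for all $e$.*

*(i) The matrix $D$ is invertible, so (1.1) and Theorem 1.2 hold.*

*(ii) If $\mathbf E\gamma_e^p<\infty$ for some $p>d$ and all $e$, then for $\mathbb P$-a.e. $\omega$ and every $K<\infty$,*
$$\max_{x\in\mathcal P,\ |x|\le K\sqrt n}n^{d/2}|p_n(0,x)-g_n(x)|\to0,\qquad\max_{x\in\mathcal P,\ |x|\le n}\frac{|\chi(x)|}{n}\to0,$$
*where $\chi$ is the corrector.*

*(iii) For each $d\ge3$ there is such a process with $\mathbf E\gamma_e^p<\infty$ for all $p<d$ and all $e$, for which both conclusions of (ii) fail almost surely.*

**Comments on the proof.** The usual proofs of the LLT rest on Sobolev and Harnack inequalities, which are unavailable here. We first prove a weak LLT, in total variation, using two tools from analysis. One is the parabolic maximum principle of Krylov [Kry] and Tso [Tso]. Discrete maximum principles of this kind are familiar for balanced walks [Law, KT], and we apply one in harmonic coordinates. The other is the argument of Allard's strong constancy lemma [All], see also [DR], which replaces the Poincaré inequality.

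The main step passes from total variation to pointwise bounds. By Egorov's theorem, the weak LLT is uniform over starting points in a stationary set $S$. A typical path is eventually always within easy reach of $S$. After the other paths are discarded, the supremum of the heat kernel satisfies a contracting recursion between times $n/2$ and $n$. A reversed martingale then shows that the discarded paths contribute little to $p_n(0,X_n)$, simultaneously for all $n$.

**Organization of the paper.** Section 2 recalls the corrector and proves a compactness property of the network. It follows that the corrector is sublinear on a set of large density. Section 3 derives Theorems 1.1 and 1.2 from two conditions, verifies these conditions, and ends with the proof of Theorem 1.3.

We write $B(z,r)$ for the closed Euclidean ball and $B_r=B(0,r)$. Sums over balls run over points of $\mathcal P$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $\mathbb Q$ and may change from line to line.

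## 2. Corrector

We begin with the standard facts about the corrector; see [KV, DFGW, BB, Bis].

**Proposition 2.1.** *There is an $\mathbb R^d$-valued function $\chi(x)=\chi(x,\omega)$, $x\in\mathcal P$, with $\chi(0)=0$ and the following properties. Write $\varphi(x)=x+\chi(x)$ and $M_n=\varphi(X_n)$.*

*(i) (Shift invariance) $\chi(x,\omega)-\chi(y,\omega)=\chi(x-y,T_y\omega)$ for $x,y\in\mathcal P$.*

*(ii) (Harmonicity) $P\varphi=\varphi$.*

*(iii) (Square integrability) There are bounded functions $G_l$ such that $\chi_l(x)=\chi(x)-G_l(T_x\omega)+G_l(\omega)$ satisfies $\mathbf E|\chi_l(X_1)|^2\to0$. Moreover $D=\mathbf E[M_1\otimes M_1]=\mathbf E[M_1\otimes X_1]$.*

*(iv) (Ergodicity) Under $\mathbf P$, the sequence $(T_{X_n}\omega,X_{n+1}-X_n)$ is stationary and ergodic, and its law is invariant under reversal of the path. For $\mathbb P$-a.e. $\omega$, $M_n/\sqrt n$ converges in law to $N(0,D)$ under $P^0_\omega$.*

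Here $-\chi(X_1)$ is the projection of $X_1$ onto the $L^2(\mathbf P)$-closure of the gradients $G(T_{X_1}\omega)-G(\omega)$. Connectedness allows one to sum these increments along paths, and it gives the ergodicity in (iv). No ellipticity is involved.

Kubota, following Biskup and Prescott [BP], proves that $\chi$ is sublinear everywhere. Under (A1)–(A3) this can fail [BCKW]. In [BP], sublinearity is needed only on a cluster of strong edges. We use the same idea, with that cluster replaced by a set given by Egorov's theorem. The next lemma controls the excursions away from such a set.

**Lemma 2.2.** *Let $Z(x,\omega)$ satisfy (i) of Proposition 2.1 and $\mathbf E|Z(X_1)|^2<\infty$. Then $\mathbf E|Z(X_n)|^2\le Cn\,\mathbf E|Z(X_1)|^2$. If $S$ is a stationary set of positive density and $\sigma_n=\min\{j\ge n:X_j\in S\}$, then $\mathbf P$-a.s.*
$$\sigma_n-n=o(n),\qquad Z(X_{\sigma_n})-Z(X_n)=o(\sqrt n).$$

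*Proof.* We use the decomposition of Lyons and Zheng [LZ]. Let $b=PZ-Z$ and $\xi_i=Z(X_{i+1})-Z(X_i)$. Put $d_i=\xi_i-b(X_i)$ and $d_i^*=-\xi_i-b(X_{i+1})$. Then
$$2Z(X_j)=\sum_{i<j}d_i-\sum_{i<j}d_i^*+b(X_0)-b(X_j).$$
The $d_i$ are martingale differences, and the $d_i^*$ are the same quantities for the reversed path. This gives the first claim.

Let $\rho=\sigma_1$. Kac's formula says that $\mathbf E[1_{\{0\in S\}}\sum_{i<\rho}Y_i]=\mathbf EY_0$ for every nonnegative stationary functional $(Y_i)$ of the chain. Together with Doob's inequality, it shows that
$$1_{\{0\in S\}}\max_{j\le\rho}\Bigl|\sum_{i<j}d_i\Bigr|\qquad\text{and}\qquad1_{\{0\in S\}}\max_{j<\rho}|b(X_j)|$$
are square integrable. On $\{0\in S\}$, the law of the excursion up to time $\rho$ is invariant under reversal. The same bounds therefore hold for $d^*$ and for $b(X_\rho)$.

Hence $Y_0=1_{\{0\in S\}}(\rho+\max_{j\le\rho}|Z(X_j)|^2)$ is integrable, and its time shifts satisfy $\max_{i\le n}Y_i=o(n)$ a.s. Apply this to the excursion that contains time $n$. $\square$

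We shall use the spatial ergodic theorem in the following form. Let $w$ be a random field on $\mathbb R^d$, covariant under integer shifts, with $E_{\mathbb Q}\int_{[0,1]^d}|w|<\infty$ and mean $\bar w$. Almost surely, $w(R\,\cdot)\to\bar w$ weakly in $L^1_{\rm loc}$ as $R\to\infty$. Equi-integrability follows by applying the theorem to $|w|1_{\{|w|>k\}}$. Consequently, almost surely,
$$\int_{B_K}w(R_jz)F_j(z)\,dz\to\bar w\int_{B_K}F\tag{2.1}$$
whenever $R_j\to\infty$ and the $F_j$ are uniformly bounded and converge in measure to $F$.

For $z\in\mathbb R^d$, let $[z]$ be the nearest point of $\mathcal P$, with ties broken lexicographically. Take for $w(z)$ the value of $\mu$ at the lattice point nearest to $z$. If $F_j(z)=f_j([R_jz])$, then (2.1) becomes
$$R_j^{-d}\sum_{x\in B_{KR_j}}\mu(x)f_j(x)\to m\int_{B_K}F.\tag{2.2}$$
Finally, let $\mathcal E_r(f)=\sum_{x,y\in B_r}\omega(x,y)|f(y)-f(x)|^2$.

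**Proposition 2.3.** *Let $D$ be invertible. For a.e. $\omega$ the following holds. Suppose that $R_j\to\infty$, that $f_j:\mathcal P\to\mathbb C$ satisfy $|f_j|\le1$, and that $\Lambda=\limsup_jR_j^{2-d}\mathcal E_{2R_j}(f_j)<\infty$. Then the functions $F_j(z)=f_j([R_jz])$ are precompact in $L^1(B_1)$. Every limit point has total variation at most $C\sqrt\Lambda$ in the open unit ball.*

*Proof.* The current $J(x,y)=\omega(x,y)(\varphi(y)-\varphi(x))$ is antisymmetric, and $\sum_yJ(x,y)=0$. By Cauchy–Schwarz, $E_{\mathbb Q}\sum_y|J(0,y)||y|<\infty$. By Proposition 2.1(iii), $E_{\mathbb Q}\sum_yJ(0,y)\otimes y=mD$.

Let $\lambda_{xy}$ be the uniform probability measure on the segment from $x$ to $y$. Let $\rho_M=M^{-d}\rho(\cdot/M)$, where $\rho$ is a smooth probability density supported in $B_1$. For $|f|\le1$, define
$$a_M(z;x,y)=J(x,y)\otimes(y-x)\,(\lambda_{xy}*\rho_M)(z),\qquad A_f(z)=\sum_{x,y}f(x)a_M(z;x,y).$$
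For a test function $\psi$, both $\sum J(x,y)f(x)\psi(x)$ and $\sum J(x,y)f(y)\psi(y)$ vanish. Therefore
$$\sum_{x,y}f(x)J(x,y)(\psi(y)-\psi(x))=-\sum_{x,y}\psi(y)J(x,y)(f(y)-f(x)).$$
With the divergence taken row by row, this says that
$$\operatorname{div}A_f=\nu_f*\rho_M,\qquad\nu_f=\sum_{x,y}J(x,y)(f(y)-f(x))\,\delta_y.\tag{2.3}$$

We compare $A_f(z)$ with $f([z])mD$. By the mean ergodic theorem, $\epsilon_M=E_{\mathbb Q}\int_{[0,1]^d}|A_1-mD|$ tends to $0$ as $M\to\infty$.

Let $w_M(z)=\sum_{x,y}|a_M(z;x,y)|$. Let $w_{M,L}(z)$ be the part of this sum coming from those $x$ that are not joined to $[z]$ by a path inside $B(z,L)$ with all conductances at least $1/L$. By connectedness and dominated convergence, the mean of $w_{M,L}$ tends to $0$ as $L\to\infty$. Writing $e_L(z)=\sum_{x,y\in B(z,L)}\omega(x,y)|f(y)-f(x)|^2$, we have
$$|A_f(z)-f([z])mD|\le|A_1(z)-mD|+2w_{M,L}(z)+w_M(z)\min\{2,C_Le_L(z)^{1/2}\}.$$

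For $f=f_j$, the integral of $e_L$ over $B_{3R_j/2}$ is $O(R_j^{d-2})$. So $e_L(R_j\,\cdot)\to0$ in measure on $B_{3/2}$. Apply (2.1) and then let $L\to\infty$. This shows that the functions
$$E_j(z)=A_{f_j}(R_jz)-F_j(z)mD$$
satisfy $\limsup_j\|E_j\|_{L^1(B_{3/2})}\le C\epsilon_M$. Now let $M=M_j\le R_j/4$ tend to infinity slowly enough that $E_j\to0$ in $L^1(B_{3/2})$. By (2.3),
$$mD\nabla F_j+\operatorname{div}E_j=\nu_j,\qquad\nu_j(z)=R_j(\nu_{f_j}*\rho_{M_j})(R_jz),\tag{2.4}$$
and
$$\|\nu_j\|_{L^1(B_{3/2})}\le R_j^{1-d}\sum_{y\in B_{7R_j/4}}\sum_x|J(x,y)||f_j(y)-f_j(x)|.$$

The terms with $x\in B_{2R_j}$ contribute at most $C\sqrt\Lambda+o(1)$, by Cauchy–Schwarz and the ergodic theorem. The other terms contribute at most
$$8R_j^{-d}\sum_{y\in B_{2R_j}}\sum_x|J(x,y)||x-y|1_{\{|x-y|\ge R_j/4\}}=o(1).$$

Choose a smooth cutoff $\zeta$ that equals $1$ on $B_1$ and is supported inside $B_{3/2}$. By (2.4), $\nabla(\zeta F_j)=\nu_j'+\operatorname{div}E_j'$. Here $\nu_j'$ is bounded in $L^1$, each $E_j'$ is a bounded function, $E_j'\to0$ in $L^1$, and both are supported in $B_{3/2}$. If $\Gamma$ is the fundamental solution of the Laplacian, then
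$$\zeta F_j=\sum_i\partial_i\Gamma*(\nu_j')_i+\sum_{i,k}\partial_i\partial_k\Gamma*(E_j')_{ik}.$$
The first sum is precompact in $L^1_{\rm loc}$, because $\nabla\Gamma\in L^1_{\rm loc}$. The second tends to $0$ in measure, because the operators $\partial_i\partial_k\Gamma*$ are of weak type $(1,1)$ [Ste].

Hence $(F_j)$ is precompact in measure on $B_1$. Being bounded, it is precompact in $L^1(B_1)$. Passing to the limit in (2.4) gives the bound on the total variation. $\square$

**Proposition 2.4.** *Let $D$ be invertible. There are stationary sets $S$ of density arbitrarily close to $1$ such that $\max_{x\in S\cap B_R}|\chi(x)|=o(R)$ a.s. Moreover, $\mathbf P$-a.s.,*
$$|\chi(X_n)|=o(\sqrt n+|X_n|).\tag{2.5}$$
*In particular, for a.e. $\omega$, $X_n/\sqrt n$ converges in law to $N(0,D)$ under $P^0_\omega$.*

*Proof.* Fix $v\in\mathbb R^d$ and $R_j\to\infty$. Proposition 2.3 applies to $f_j=e^{iv\cdot\chi_l/R_j}$, with $\Lambda\le C|v|^2\mathbf E|\chi_l(X_1)|^2$. Since $\chi-\chi_l$ is bounded, the limit points are those of $e^{iv\cdot\chi([R_jz])/R_j}$, whatever $l$ is. Letting $l\to\infty$, we see that they are constants of modulus one.

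By Lévy's continuity theorem, $(\chi([Rz])-\chi([Rz']))/R\to0$ in measure on $B_1\times B_1$. So there are vectors $m_R$ such that $(\chi([Rz])-m_R)/R\to0$ in measure on $B_1$. Comparing the radii $R$ and $2R$ gives $m_{2R}-m_R=o(R)$, whence $m_{2^k}=o(2^k)$. It follows that
$$\beta_R(\omega):=R^{-d}\int_{B_R}\min\{1,|\chi([z])|/R\}\,dz\to0\quad\text{a.s.}$$

By Egorov's theorem, the convergence along integers $R$ is uniform on a set $\Omega_S$ of probability close to $1$. Let $x\in S$ and $R=\lceil|x|\rceil$. The set $B_R\cap B(x,R)$ has volume at least $cR^d$. Integrating the triangle inequality over it gives
$$\min\{1,|\chi(x)|/R\}\le C\bigl(\beta_R(\omega)+\beta_R(T_x\omega)\bigr).$$
This proves the first claim. Lemma 2.2, applied to $Z=\chi$ and to $Z(x)=x$, now gives (2.5). The last claim follows from (2.5) and Proposition 2.1(iv). $\square$

The bound (2.5) also transfers the functional limit theorem from $M$ to $X$, but we need only the central limit theorem.

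## 3. Proof of main results

We first settle the singular case of Theorem 1.1. Lemma 2.2, applied to $\chi_l$, gives $\mathbf E|\chi(X_n)|^2=o(n)$. Hence $X_n/\sqrt n$ converges in law to $N(0,D)$ under $\mathbf P$.

Suppose that $D$ is singular, and let $L,\varepsilon>0$. There is a bounded open box $V$ of volume at most $\varepsilon/L$ and of $N(0,D)$-measure at least $1-\varepsilon$. Then
$$P^0_\omega\bigl(p_n(0,X_n)\le Ln^{-d/2},\ X_n\in\sqrt nV\bigr)\le Ln^{-d/2}\mu(\sqrt nV).$$
The right side converges a.s. to $Lm|V|\le m\varepsilon$, and the claim follows.

From now on $D$ is invertible. We derive the theorems from the following two conditions, which are verified in Proposition 3.5.

- **(L)** Almost surely, $\Delta_n(\omega):=\sum_x\mu(x)|p_n(0,x)-g_n(x)|\to0$.
- **(C)** Let $\delta_0=2^{-d-2}m|B_1|$. Let $\mathcal C_R(\omega)$ be the infimum of $R^{2-d}\mathcal E_{2R}(f)$ over those $f:\mathcal P\to[0,1]$ for which both $\{f=0\}\cap B_R$ and $\{f=1\}\cap B_R$ have $\mu$-measure at least $\delta_0R^d$. Then $\liminf_R\mathcal C_R\ge c$ a.s.

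Fix $0<\varepsilon_0\le1/4$. By Egorov's theorem and the ergodic theorem, there is a set of environments of $\mathbb P$-probability at least $1-\varepsilon_0$ on which the following hold uniformly:

- $\Delta_n\to0$;
- $R^{-d}\mu(B(Rz,R))\to m|B_1|$, locally uniformly in $z$;
- for all large integers $R$, $\mathcal C_R\ge c$ and $\sum_{x\in B_{3R}}\sum_y\omega(x,y)|y-x|^2\le CR^d$.

Let $S_0$ be the corresponding stationary set, and put
$$S=\{x\in S_0:\ \mu(S_0\cap B(x,r))>\tfrac12\mu(B(x,r))\text{ for all integers }r\ge R_0\}.$$
We choose $R_0$ so large that $S$ has density at least $1-2\varepsilon_0$. Let $\sigma=\min\{j\ge0:X_j\in S\}$ and
$$\eta_n(x)=E^x_\omega\Bigl[\min\Bigl\{1,\ \frac{\sigma}{n}+\frac{|X_\sigma-x|}{\sqrt n}\Bigr\}\Bigr].$$
By the Markov property and Lemma 2.2, $\eta_n(X_n)$ is the conditional expectation, given $X_0,\dots,X_n$, of a bounded variable that tends to $0$ a.s. Dominated convergence for conditional expectations along a filtration gives
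$$\eta_n(X_n)\to0\quad\text{a.s.}\tag{3.1}$$

Throughout, $n'=\lfloor n/2\rfloor$.

**Lemma 3.1.** *Let $w:\mathcal P\to[0,b]$ satisfy $\sum_z\mu(z)w(z)\le1$. If $0<\delta\le1/6$ and $\eta_n(x)\le\delta^2$, then*
$$\Bigl|P^{n-n'}w(x)-\sum_z\mu(z)w(z)g_{n-n'}(z-x)\Bigr|\le C\delta n^{-d/2}+(\delta+o(1))\,b,$$
*where $o(1)$ is uniform in $x$, $w$ and $\delta$.*

*Proof.* The event $\{\sigma\le\delta n,\ |X_\sigma-x|\le\delta\sqrt n\}$ has $P^x_\omega$-probability at least $1-\delta$. Its complement contributes at most $\delta(b+Cn^{-d/2})$ to the difference.

On the event, apply the strong Markov property at $\sigma$. Put $y=X_\sigma\in S$ and $t=n-n'-\sigma\ge n/3$. Then $P^tw(y)$ differs from $\sum_z\mu(z)w(z)g_t(z-y)$ by at most $b\Delta_t(T_y\omega)=o(1)b$. Finally, $|g_t(z-y)-g_{n-n'}(z-x)|\le C\delta n^{-d/2}$ for all $z$. $\square$

Weak convergence is uniform over bounded equi-Lipschitz families of test functions. Proposition 2.4 therefore gives
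$$\sup_x\bigl|E^0_\omega[g_{n-n'}(X_{n'}-x)]-g_n(x)\bigr|=o(n^{-d/2}).\tag{3.2}$$

We can now carry out the main step.

**Proposition 3.2.** *Theorem 1.2(i) holds. Moreover, almost surely,*
$$n^{d/2}\bigl(p_n(0,X_n)-g_n(X_n)\bigr)\to0,\tag{3.3}$$
*and for every $\varepsilon>0$,*
$$\sup_{n\ge1}n^{d/2}p_n(0,X_n)e^{(1-\varepsilon)\|X_n\|^2/2n}<\infty.\tag{3.4}$$

*Proof.* Fix a typical $\omega$ and $0<\varepsilon<1/4$. Let $\xi_j=M_j-M_{j-1}$, $a(x)=E^x_\omega[\xi_1\otimes\xi_1]$, and
$$V_n=\frac13\sum_{j=n'+1}^n\bigl(\xi_j\otimes\xi_j+2a(X_j)\bigr).$$
By the ergodic theorem, $V_n/(n-n')\to D$ a.s. Combine this with (2.5) and (3.1), and apply Egorov's theorem under $P^0_\omega$. We obtain numbers $\delta_n\downarrow0$ such that, for all large $N$, with probability at least $1-\varepsilon/2$ every $n>N$ satisfies
$$\eta_n(X_n)\le\delta_n^2,\qquad|\chi(X_n)|\le\delta_n(\sqrt n+|X_n|),\qquad V_n\le(1+\delta_n)(n-n')D.\tag{3.5}$$

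Fix $N\ge2$ with $\delta_N$ sufficiently small in terms of $\varepsilon$. Then fix $N_1$ such that $\max_{j\le N}|X_j|\le N_1$ with probability at least $1-\varepsilon/2$. Let $A_n$ be the event that $|X_j|\le N_1$ for $j\le\min\{n,N\}$ and that (3.5) holds at all times in $(N,n]$. Then $A=\bigcap_nA_n$ has probability at least $1-\varepsilon$. Put
$$v_n(x)=P^0_\omega(A_n,\ X_n=x)/\mu(x).$$
By the Markov property and reversibility,
$$v_n\le P^{n-n'}v_{n'}\le p_n(0,\cdot)\le1/\mu(0).\tag{3.6}$$

*Step 1: the supremum of $v_n$.* Let $b_n=\sup_xv_n(x)$. If $n>N$ and $v_n(x)>0$, then $\eta_n(x)\le\delta_n^2$. So Lemma 3.1, with $w=v_{n'}$, gives
$$b_n\le Cn^{-d/2}+o(1)\,b_{n'}.$$
Since $n\le3n'$, induction yields $b_n=O(n^{-d/2})$.

*Step 2: the Gaussian factor.* Let $\alpha=1-\varepsilon/2$ and
$$\beta_n=\sup_xn^{d/2}v_n(x)e^{\alpha\|\varphi(x)\|^2/2n}.$$
This is finite for $1\le n\le N$. Let $n>N$ and $k=n-n'$. Reversing the path on $[n',n]$ gives
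$$v_n(x)\le E^x_\omega\bigl[v_{n'}(X_k);\ \hat V_k\le(1+\delta_n)kD\bigr],\qquad\hat V_k=\frac13\sum_{j=1}^k\bigl(\xi_j\otimes\xi_j+2a(X_{j-1})\bigr).$$

We use Delyon's inequality $e^{s-s^2/6}\le1+s+s^2/3$ [Del]. It holds because the logarithm of the right side divided by the left has derivative $s^3/(9+9s+3s^2)$. It implies that $\exp\{\theta\cdot(M_k-M_0)-\frac12\theta\cdot\hat V_k\theta\}$ is a supermartingale in $k$, for every $\theta\in\mathbb R^d$. Also, for every $y$,
$$-\frac{\alpha\|y\|^2}{2n'}\le\theta\cdot y+\frac{n'}{2\alpha}\,\theta\cdot D\theta.$$
Take $s_n=(1+\delta_n)k+n'/\alpha$ and $\theta=-D^{-1}\varphi(x)/s_n$. Together these bounds give
$$v_n(x)\le\beta_{n'}(n')^{-d/2}e^{-\|\varphi(x)\|^2/2s_n}.$$

Since $\delta_N$ is small, $s_n\le n/\alpha'$ for some fixed $\alpha'>\alpha$. Choose $K$ with $3^{d/2}e^{-(\alpha'-\alpha)K^2/2}\le1$. In the supremum defining $\beta_n$, the sites with $\|\varphi(x)\|\ge K\sqrt n$ then give at most $\beta_{n'}$. By Step 1, the other sites give $O(1)$. Hence $(\beta_n)$ is bounded. The second condition in (3.5) lets us replace $\alpha\|\varphi(x)\|^2$ by $(1-\varepsilon)\|x\|^2$, at the cost of a constant factor. This proves Theorem 1.2(i).

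*Step 3: removing the restriction to $A$.* Apply Lemma 3.1 again, now using Step 1, (3.2) and $P^0_\omega(A_{n'})\ge1-\varepsilon$. On $A$ we obtain
$$-C\varepsilon-o(1)\le n^{d/2}\bigl(P^{n-n'}v_{n'}(X_n)-g_n(X_n)\bigr)\le o(1).\tag{3.7}$$

Let $\mathcal T_n$ be the $\sigma$-field generated by $(X_j)_{j\ge n}$. By the Markov property,
$$1-\frac{v_n(X_n)}{p_n(0,X_n)}=P^0_\omega(A_n^c\mid X_n)=P^0_\omega(A_n^c\mid\mathcal T_n)\le P^0_\omega(A^c\mid\mathcal T_n).$$
The right side is a reversed martingale with mean at most $\varepsilon$. By Doob's inequality, with probability at least $1-\sqrt\varepsilon$,
$$p_n(0,X_n)\le(1-\sqrt\varepsilon)^{-1}v_n(X_n)\quad\text{for all }n.$$
Combine this with (3.6), (3.7) and Step 2. With probability at least $1-2\sqrt\varepsilon$, the bound (3.4) holds and the quantity in (3.3) is eventually at most $C\sqrt\varepsilon$ in absolute value. Now let $\varepsilon\to0$. $\square$

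We turn to the lower bound. A chain of balls from $0$ to $y$ may have to cross regions that contain no point of $S$. We cross them by means of (C) and Moser's logarithmic energy estimate.

**Proposition 3.3.** *For every $\varepsilon>0$, the bound in Theorem 1.2(ii) holds on $S$.*

*Proof. Step 1: nearby points.* For each $K\ge1$ and all large $t$, we claim that
$$p_t(x,y)\ge t^{-d/2}e^{-\|x-y\|^2/2t-CK}\qquad\text{if }x,y\in S_0,\ |x-y|\le K\sqrt t.\tag{3.8}$$
Write $t=t_1+t_2$ with $|t_1-t_2|\le1$. The ball $B=B(\frac{x+y}2,\sqrt t)$ has $\mu(B)\ge ct^{d/2}$. For $z\in B$, both $g_{t_1}(z-x)$ and $g_{t_2}(z-y)$ are at least $t^{-d/2}e^{-\|x-y\|^2/4t-CK}$.

Since (L) is uniform on $S_0$, the kernels $p_{t_1}(x,z)$ and $p_{t_2}(y,z)$ are at least half of this, outside a set of $\mu$-measure $o(t^{d/2})$. Summing their product over $B$ against $\mu$ gives (3.8).

*Step 2: a rough bound for distant points.* We claim that, for some $n_0$,
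$$p_n(x,y)\ge n^{-d/2}e^{-C(1+|x-y|^2/n)}\qquad\text{if }x,y\in S,\ n\ge n_0,\ |x-y|\le n/n_0.\tag{3.9}$$
Let $r$ be a large integer, let $H$ be the hitting time of $S_0\cap B(y,r)$, and let $u(z)=E^z_\omega[(1+r^{-2})^{-H}]$. Then $u>0$ and $Pu\le(1+r^{-2})u$.

Take $o\in\{x,y\}$ and an integer $R\ge r$. Let $\psi$ be $R^{-1}$-Lipschitz with values in $[0,1]$, equal to $1$ on $B(o,2R)$ and to $0$ outside $B(o,3R)$. With $s=u(z')/u(z)$,
$$\psi(z)^2(s-1)+\psi(z')^2(s^{-1}-1)=\bigl(\psi(z)s^{1/2}-\psi(z')s^{-1/2}\bigr)^2-(\psi(z)-\psi(z'))^2.$$
Multiply by $\omega(z,z')$ and sum. The left side becomes $2\sum\mu\psi^2(Pu/u-1)\le Cr^{-2}R^d$. Since $(s^{1/2}-s^{-1/2})^2\ge(\log s)^2$, we get
$$\sum_{z,z'\in B(o,2R)}\omega(z,z')|\log u(z')-\log u(z)|^2\le C(R/r)^2R^{d-2}.$$

For a ball $B$, let $q(B)$ be a $\mu$-median of $\log u$ on $B$. Suppose that $B,B'\subset B(o,R)$ have centers in $\{x,y\}$ and radii at least $R/2$. Each then has $\mu$-measure at least $2\delta_0R^d$. If their medians differ, truncate $\log u$ between them and rescale it to $[0,1]$. The lower bound on $\mathcal C_R(T_o\omega)$ gives
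$$|q(B)-q(B')|\le CR/r.$$

Apply this to the balls $B(x,2^ir)$ and $B(y,2^ir)$, up to the first radius that is at least $|x-y|$. Summing the geometric series gives
$$|q(B(x,r))-q(B(y,r))|\le C(1+|x-y|/r).$$
By the definition of $S$, $q(B(y,r))=0$. By (L) at $x$, $u(x)\ge e^{-1}P^{r^2}u(x)\ge ce^{q(B(x,r))}$. Hence $u(x)\ge e^{-\Theta}$, where $\Theta=C(1+|x-y|/r)\ge1$.

Choose $r=\lfloor c_1\min\{\sqrt n,\ n/|x-y|\}\rfloor$, with $c_1\le1/2$ so small that $n/(4r^2)\ge2\Theta$. This $r$ is large if $n_0$ is. Then
$$P^x_\omega(H\le n/2)\ge u(x)-e^{-n/4r^2}\ge e^{-\Theta}/2.$$
On this event, $p_{n-H}(X_H,y)\ge cn^{-d/2}$ by (3.8). Since $\Theta\le C(1+|x-y|^2/n)$, the strong Markov property gives (3.9).

*Step 3: the exact exponent.* The walk reaches a fixed point of $S$ in a fixed time with positive probability, so we may assume that $0\in S$. Fix a large $K$. Let $y\in S$, $|y|\le\delta n$ and $n\ge1/\delta$, where $\delta=\delta(\omega,K)$ is small. Put $N=\lfloor|y|^2/(K^2n)\rfloor$.

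If $N<K$, then (3.9) suffices. Otherwise let $t=n/N$. Then $K\sqrt t\le|y|/N\le2K\sqrt t$, and both $t$ and $|y|$ are large when $\delta$ is small.

Call $z\in\mathbb R^d$ *good* if $\mu(S\cap B(z,r))\ge\frac m4|B_r|$ for all $r\ge r_1$. By the ergodic theorem, the points that are not good have an asymptotic volume fraction that tends to $0$ as $r_1\to\infty$. Fix $r_1$ such that, for all large $|y|$, their volume in $B_{2|y|}$ is at most $K^{-1}|B_{|y|/K}|$. We may assume that $\sqrt t\ge r_1$.

Averaging over $a\in B_{|y|/K}$, we find $a$ such that at most $N/K$ of the points $z_i=a+iy/N$, $1\le i\le N$, are not good. Retain those $i\in[N/K,\,N-N/K]$ for which $z_i$ is good. Bound $p_n(0,y)$ from below by requiring that $X_{\lfloor it\rfloor}\in S\cap B(z_i,\sqrt t)$ for each retained $i$. Each of these sets has $\mu$-measure at least $ct^{d/2}$.

By (3.8), a passage between retained indices $i$ and $i+1$ has probability at least $\exp\{-\|y\|^2/(2nN)-CK\}$.

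The remaining passages, including the first and the last, span at most $6N/K$ indices in total. One that spans $j$ indices has displacement at most $3j|y|/N$ and duration comparable to $jt$. By (3.9) it contributes a factor at least $e^{-CK^2j}$, with an extra factor $n^{-d/2}$ for the last passage. Therefore
$$p_n(0,y)\ge n^{-d/2}\exp\Bigl\{-\frac{\|y\|^2}{2n}-CKN\Bigr\}\ge n^{-d/2}\exp\Bigl\{-\frac{\|y\|^2}{2n}-\frac{C|y|^2}{Kn}\Bigr\}.$$
Since $C$ does not depend on $K$, the proposition follows. $\square$

*Proof of Theorems 1.1 and 1.2, given (L) and (C).* Theorem 1.2 follows from Propositions 3.2 and 3.3, with $\varepsilon_0=\varepsilon/2$.

For (1.1), note that $j\mapsto p_{n-j}(0,X_j)$ is a bounded martingale under $P^x_\omega$. So $\eta_n(x)\le\delta^2$ with $\delta<1$ implies
$$p_n(0,x)\ge(1-\delta)\min\{p_t(0,y):\ (1-\delta)n\le t\le n,\ y\in S,\ |y-x|\le\delta\sqrt n\}.$$
Reversibility gives $\mathbf EX_1=0$, so $X_n=o(n)$ a.s. By (3.1) and Proposition 3.3, almost surely, for every $\varepsilon>0$,
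$$\inf_{n\ge1}n^{d/2}p_n(0,X_n)e^{(1+\varepsilon)\|X_n\|^2/2n}>0.$$
Together with (3.4), this bounds the left side of (1.1) in absolute value by $\varepsilon\|X_n\|^2/n$ whenever $|X_n|\ge K\sqrt n$, for some random $K<\infty$. Along the times at which $|X_n|<K\sqrt n$, it tends to $0$ by (3.3). $\square$

It remains to verify (L) and (C). For (L), we must first exclude concentration of the walk on few sites. The following version of Krylov's estimate needs no assumption on the geometry of the state space.

**Lemma 3.4.** *Let $(Z_j)$ be a Markov chain on a countable set, with kernel $\Pi$, started at $o$. Let $\varphi$ be an $\mathbb R^d$-valued function with $\Pi\varphi=\varphi$, $\varphi(o)=0$ and $s^2=E|\varphi(Z_k)|^2\in(0,\infty)$. Let $H$ be a finite set of pairs $(j,x)$ with $0\le j<k$, such that*
$$\kappa(x):=\inf_{|v|=1}\sum_y\Pi(x,y)|v\cdot(\varphi(y)-\varphi(x))|\ge\theta>0\quad\text{for all }(j,x)\in H.$$
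*Then*
$$I:=\sum_{j<k}P\bigl((j,Z_j)\in H\bigr)\le C_d\,(s/\theta)^{d/(d+1)}(\#H)^{1/(d+1)}.$$

*Proof.* Assume that $I>0$, and put $b=I/(2s^2)$. For $x$ in the support of $Z_j$, let
$$G_j(x)=E\Bigl[\sum_{i=j}^{k-1}1_H(i,Z_i)-b|\varphi(Z_k)|^2\ \Big|\ Z_j=x\Bigr].$$
Then $G_0(o)=I/2$ and $G_j=1_H(j,\cdot)+\Pi G_{j+1}$. The set
$$W=\{(h,v)\in\mathbb R\times\mathbb R^d:\ |v|^2/4b\le h<I/2\}$$
has volume $c_dI^{d+1}s^{-d}$.

For $(h,v)\in W$, the function $\ell=h+v\cdot\varphi$ satisfies $\ell\ge G_k$ and $\ell(o)<G_0(o)$. Let $j<k$ be the largest index for which $\ell(x)<G_j(x)$ at some $x$, and assign such a pair $(j,x)$ to $(h,v)$. Then $\ell-G_{j+1}\ge0$, and
$$0\le\Pi(\ell-G_{j+1})(x)<1_H(j,x).$$
In particular $(j,x)\in H$.

If $\ell$ and $\ell'$ are assigned the same pair, it follows that $\Pi|\ell-\ell'|(x)<2$. Hence $|\ell(x)-\ell'(x)|<2$ and $\theta|v-v'|<4$. The map $(h,v)\mapsto(\ell(x),v)$ preserves volume. So $W$ is covered by $\#H$ sets, each of volume at most $C_d\theta^{-d}$. $\square$

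**Proposition 3.5.** *Conditions (L) and (C) hold.*

*Proof.* For (C), suppose that $R_j\to\infty$ and that admissible functions $f_j$ satisfy $R_j^{2-d}\mathcal E_{2R_j}(f_j)\le\Lambda$. Let $F$ be a limit point given by Proposition 2.3, and let $\bar F$ be its mean on $B_1$. The Poincaré inequality for functions of bounded variation gives $\int_{B_1}|F-\bar F|\le C\sqrt\Lambda$. On the other hand, $R_j^{-d}\sum_{B_{R_j}}\mu|f_j-\bar F|\ge\delta_0$. By (2.2), $\Lambda\ge c$.

For (L), fix $\varepsilon>0$. We first show that there is $L<\infty$ such that, a.s. for all large $n$,
$$\sum_x\mu(x)\bigl(p_n(0,x)-Ln^{-d/2}\bigr)_+\le\varepsilon.\tag{3.10}$$

The linear span of the differences $\varphi(x)-\varphi(y)$ is shift invariant, hence deterministic. It equals $\mathbb R^d$, because $D$ is invertible. The graph is connected and $|v\cdot M_l|$ is a submartingale, so a.s. $\inf_{|v|=1}E^0_\omega|v\cdot M_l|>0$ for all large $l$. We may therefore choose $l$ and $\theta$ such that, with $\Pi=P^l$, the stationary set
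$$\mathcal G=\{x:\ \kappa(x)\ge\theta,\ \mu(x)\ge\theta\}$$
has density greater than $1-\varepsilon/2$.

By (A3), the spectrum of $P$ lies in $[-1/3,1]$, and so does that of the environment chain. In particular the $l$-step environment chain is ergodic. Put $k=\lfloor n/l\rfloor$. Hopf's pointwise ergodic theorem for Markov operators on $L^1$ gives, a.s. for large $n$,
$$\sum_{j<k}P^0_\omega(X_{lj}\notin\mathcal G)\le\varepsilon k/2,\qquad E^0_\omega|M_{lk}|^2=\sum_{i<lk}P^i(\operatorname{tr}a)(0)\le Cn.$$

Let $H$ consist of the pairs $(j,x)$ with $j<k$, $x\in\mathcal G$ and $p_{lj}(0,x)>Ln^{-d/2}$. Then $\#H\le kn^{d/2}/(L\theta)$. Lemma 3.4 bounds the expected number of visits to $H$ by $C_{l,\theta}\,kL^{-1/(d+1)}$. For large $L$ this is at most $\varepsilon k/2$.

Hence some $j<k$ satisfies $P^0_\omega(p_{lj}(0,X_{lj})>Ln^{-d/2})\le\varepsilon$. By Jensen's inequality, $\sum_x\mu(x)(p_t(0,x)-b)_+$ is nonincreasing in $t$ for each fixed $b\ge0$. This proves (3.10).

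Now let $w=\min\{p_{n'}(0,\cdot),\,L(n')^{-d/2}\}$ and $h_n=P^{n-n'}w$. For large $n$,
$$0\le h_n\le p_n(0,\cdot),\qquad\sum\mu h_n\ge1-\varepsilon,\qquad h_n\le CLn^{-d/2}.$$
We have $(1-\lambda)\lambda^{2t}\le1/t$ on $[-1/3,1]$. By the spectral theorem, the total Dirichlet energy of $h_n$ is thus at most $Cn^{-1}\sum\mu w^2\le CLn^{-d/2-1}$.

By Proposition 2.3, applied with radii $K\sqrt n$, every sequence has a subsequence along which $n^{d/2}h_n([\sqrt nz])$ converges in $L^1_{\rm loc}$ to some $U$. By (2.2) and the central limit theorem of Proposition 2.4, $U\le g_1$ a.e. and $m\int U\ge1-\varepsilon$. Applying (2.2) again, along this subsequence,
$$\limsup_n\sum_{x\in B_{K\sqrt n}}\mu(x)|p_n(0,x)-g_n(x)|\le\varepsilon+m\int(g_1-U)\le2\varepsilon.$$
The sum outside $B_{K\sqrt n}$ is small for large $K$, by the central limit theorem and the bound $\mu(B_r)=O(r^d)$. Since $\varepsilon$ is arbitrary, (L) holds. $\square$

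This completes the proofs of Theorems 1.1 and 1.2. We turn to discrete point processes.

Let $f$ be finitely supported on $\mathcal P$. For each coordinate direction, $|f(x)|$ is at most the sum of $|\nabla f|$ over the edges of the line through $x$ in that direction. The Loomis–Whitney inequality then gives, with counting measures on vertices and edges,
$$\|f\|_{d/(d-1)}\le\|\nabla f\|_1.\tag{3.11}$$
By Varopoulos' theorem [Var], this implies
$$\sup_{x,y}p_n(x,y)\le Cn^{-d/2}.\tag{3.12}$$
This isoperimetric argument is due to Berger and Rosenthal [BR]. The next lemma says that, when $p>d$, a set of large density is within easy reach of every site.

**Lemma 3.6.** *Assume the moment condition of Theorem 1.3(ii). Let $S$ be a stationary set of density at least $1-\varepsilon$, and let $\tau$ be the exit time from $U=(\mathcal P\cap B_{2R})\setminus S$. Almost surely, for all large $R$, all $x\in\mathcal P\cap B_R$ and all $j\ge1$,*
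$$P^x_\omega(\tau>j)\le C\varepsilon R^dj^{-d/2},\qquad E^x_\omega[\min\{|X_\tau-x|,R\}]\le qR,\qquad P^x_\omega(X_\tau\notin S)\le q,$$
*where $q=C_p\,\varepsilon^{1/d-1/p}$.*

*Proof.* For large $R$ we have $\#U\le C\varepsilon R^d$, so the first bound follows from (3.12). The third follows from the second, since $X_\tau\notin S$ forces $|X_\tau-x|>R$.

For the second bound we use Stampacchia's method [Sta]. Let $\Gamma$ be the $\ell^p$ norm of the lengths of the edges that have an endpoint in $B_{2R}$. By the ergodic theorem, $\Gamma\le C_pR^{d/p}$ for large $R$.

Put $f(y)=\min\{|y-x|,R\}$ and $w(y)=E^y_\omega f(X_\tau)-f(y)$. Then $w$ vanishes outside $U$, and $w+f$ is harmonic in $U$. For $s\ge0$, let $w_s=(w-s)_+$ and $\Phi(s)=\#\{w>s\}$.

Test the equation against $w_s$. This bounds $\|\nabla w_s\|_2$ by the $\ell^2$ norm of $\nabla f$ over the edges that meet $\{w>s\}$, of which there are at most $2d\Phi(s)$. By (3.11) and Hölder's inequality, for $t>s$,
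$$(t-s)\Phi(t)^{1-1/d}\le\|\nabla w_s\|_1\le C\Gamma\,\Phi(s)^{1-1/p}.$$
Thus $\Phi$ is at least halved when $s$ increases by $C\Gamma\Phi(s)^{1/d-1/p}$. Since $p>d$, these increments are bounded by a convergent geometric series. So $\max w\le C_p\Gamma(\#U)^{1/d-1/p}\le qR$. Evaluate this at $x$. $\square$

*Proof of Theorem 1.3.* Assumptions (A1)–(A3) hold, and (3.12) excludes the singular case of Theorem 1.1. This proves (i).

For (ii), fix $K\ge1$ and $0<\delta\le1/6$. Take the set $S$ constructed at the beginning of this section, with $\varepsilon_0$ small. Lemma 3.6 with $R=K\sqrt n$ shows that $\eta_n\le\delta^2$ on $\mathcal P\cap B_{K\sqrt n}$ for all large $n$. Apply Lemma 3.1 to $w=p_{n'}(0,\cdot)$, and use (3.2) and (3.12). This gives
$$\max_{x\in\mathcal P\cap B_{K\sqrt n}}n^{d/2}|p_n(0,x)-g_n(x)|\le C\delta+o(1),$$
which proves the uniform LLT.

For the corrector we use an iteration in the manner of [BP]. Take $S$ from Proposition 2.4, with density so close to $1$ that $3^dq\le1/2$. Put $\Psi(R)=\max_{\mathcal P\cap B_R}|\chi|$. Edges with an endpoint in $B_{2R}$ have length $O(R^{d/p})=o(R)$, so $X_\tau\in B_{3R}$ for large $R$.

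By Lemma 3.6, each $x\in\mathcal P\cap B_R$ is joined to $S$ by a self-avoiding path in $B_{3R}$. This path has $O(R^d)$ edges, and $\mathcal E_{3R}(\chi)=O(R^d)$. Cauchy–Schwarz therefore gives $\Psi(R)=O(R^d)$.

Harmonicity gives $\chi(x)=E^x_\omega[\chi(X_\tau)+X_\tau-x]$. By Lemma 3.6 and sublinearity on $S$,
$$\Psi(R)\le5qR+q\Psi(3R)$$
for all large $R$. Iterating, we get $\Psi(R)\le10qR$. Since $q$ can be made arbitrarily small, (ii) follows.

For (iii), place independent stationary renewal processes on the lines parallel to $e_1$, with gap law proportional to $j^{-d-1}$, $j\ge1$. The resulting point process is mixing. Any two adjacent lines contain points with the same first coordinate, so the graph is connected. The gaps in the directions $\pm e_1$ have moments of all orders $p<d$, and the other gaps are geometric.

Fix an integer $K\ge2$, and let $R$ run through the large powers of $2$. Consider the lines whose distance from the origin lies in $(R/2,R]$. There are at least $cR^{d-1}$ of them. On such a line, look for a point $x$ with $0\le x_1\le R$, left gap $1$, and right gap in $[KR,2KR]$.

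These events are disjoint for different $x_1$, so such a point exists on a given line with probability at least $cK^{-d}R^{1-d}$. Different values of $R$ use different lines. By the Borel–Cantelli lemma, such a point exists a.s. for infinitely many $R$.

Let $y$ be the right neighbor of $x$, and let $n=R^2$. Then $|x|\le2R$, $KR\le|y|\le(2K+2)R$, and
$$p_{n+1}(0,y)\ge p_n(0,x)/4d.$$
For large $K$ this contradicts the uniform LLT.

Finally, harmonicity at $x$ shows that the sum of $\chi(z)-\chi(x)$ over the neighbors $z$ of $x$ has norm at least $KR-1$. All these neighbors lie within distance $O(R)$ of the origin. Hence $\chi$ is not pointwise sublinear. $\square$
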